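\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\td}{td}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\oo}{\mathcal O}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Fundamental groups of derived equivalent varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
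\maketitle

\begin{abstract}
We study how much of the fundamental group of a smooth complex projective
variety is determined by its derived category. If $D^b(X)\simeq D^b(Y)$, we
prove that
$$
\pi_1(X)/N_X\simeq\pi_1(Y)/N_Y
$$
for finitely generated virtually abelian normal subgroups $N_X$ and $N_Y$.
There is no restriction on the dimension, the Kodaira dimension or the
irregularity, and the kernels cannot in general be taken finite. It follows
that having a virtually abelian, virtually nilpotent, amenable or large
fundamental group is a derived invariant. So are bounded cohomology,
Zariski-dense representations in adjoint semisimple groups, fibrations over
hyperbolic orbifold curves, and weak specialness. The two fundamental groups
are commensurable up to finite kernels if $\kappa(X)\geqslant\dim X-2$, if $X$
has maximal Albanese dimension, or if $X$ is a threefold with
$K_X\not\equiv0$.
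\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A basic problem about derived categories of coherent sheaves is to decide
which topological invariants of a smooth projective variety they determine.
For a variety of general type, every Fourier--Mukai partner is birational to
it by a theorem of Kawamata \cite{Kaw02}, and so has the same fundamental
group. For surfaces, the partners are described explicitly in
\cite{BM01,Kaw02}. In higher dimension the fundamental group can change. Bak
\cite{Bak09} and Schnell \cite{Sch12} found a simply connected Calabi--Yau
threefold which is derived equivalent to one with fundamental group
$(\zz/8\zz)^2$.

In the positive direction, Popa and Schnell \cite{PS11} proved that derived
equivalent varieties have isogenous Picard varieties, so that the rank of the
abelianization of $\pi_1$ is a derived invariant. This was followed by
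invariance results for fibrations over curves of genus at least two and over
other irregular bases \cite{LP15,CP19,Lom22,CL22}. These results come from the
action of $\Pic^0$ on the derived category. They give no information when
$b_1=0$, and the recent progress on Hodge numbers, such as \cite{Abu26}, does
not concern the nonabelian part of $\pi_1$.

This leaves open how far apart the two fundamental groups can be. For example,
can a simply connected variety be derived equivalent to one whose fundamental
group contains a nonabelian free group? We show that it cannot. In every
dimension, the fundamental group is a derived invariant up to a virtually
abelian normal subgroup.

\subsection*{Main results}

Throughout, $X$ and $Y$ are smooth connected complex projective varieties with
$D^b(X)\simeq D^b(Y)$, and $n$ is their common dimension.

\begin{maintheorem}\label{thm:A}
There are a group $\Gamma$ and exact sequences
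$$
1\to N_X\to\pi_1(X)\to\Gamma\to1,
\qquad
1\to N_Y\to\pi_1(Y)\to\Gamma\to1,
$$
where $N_X$ and $N_Y$ are quotients of fundamental groups of projective
manifolds with trivial canonical bundle. In particular, $N_X$ and $N_Y$ are
finitely generated and virtually abelian.
\end{maintheorem}

The theorem concerns the topological fundamental groups, and no residual
finiteness is assumed. It becomes false if the kernels are required to be
finite; see Example~\ref{ex:sharp}. The next result compares the kernels. Put
$$
T_X:=\ker\bigl(N_X\to H_1(N_X,\qq)\bigr),
$$
and define $T_Y$ in the same way.

\begin{maintheorem}\label{thm:B}
There is a $\Gamma$-module $\Lambda$, free of finite rank over $\zz$, such that
$\pi_1(X)/T_X$ and $\pi_1(Y)/T_Y$ both embed with finite index in
$\Lambda\rtimes\Gamma$. The groups $T_X$ and $T_Y$ are finite in each of the
following cases:
\begin{enumerate}
\item $K_X$ or $-K_X$ has Iitaka dimension at least $n-2$;
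\item $n=3$ and $K_X$ is not numerically trivial;
\item $X$ has maximal Albanese dimension.
\end{enumerate}
In these cases $\pi_1(X)$ and $\pi_1(Y)$ are commensurable up to finite
kernels. In particular, one is finite if and only if the other is.
\end{maintheorem}

A group is \emph{large} if a subgroup of finite index surjects onto a free
group of rank two. A \emph{hyperbolic pencil} on $X$ is a surjective morphism
$X\to\Sigma$ with connected fibers onto a smooth curve such that
$$
2g(\Sigma)-2+\sum_{t\in\Sigma}\Bigl(1-\frac1{\mu_t}\Bigr)>0,
$$
where $\mu_t$ is the greatest common divisor of the multiplicities in the
fiber over $t$. The curve $\Sigma$ may be rational or elliptic. A variety is
\emph{weakly special} if none of its finite \'etale covers rationally dominates
a positive-dimensional variety of general type.

\begin{maintheorem}\label{thm:C}
The following statements hold.
\begin{enumerate}
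\item If $\pi_1(X)$ is virtually abelian, virtually nilpotent, amenable or
large, then so is $\pi_1(Y)$.
\item The quotients of $\pi_1(X)$ and $\pi_1(Y)$ by their amenable radicals are
isomorphic. The bounded cohomology groups $H^*_b(X,\mathbb R)$ and
$H^*_b(Y,\mathbb R)$ are isometrically isomorphic.
\item For every connected semisimple algebraic group $G$ of adjoint type,
there is an image-preserving bijection between the Zariski-dense
representations of $\pi_1(X)$ and of $\pi_1(Y)$ in $G$.
\item There is a bijection between the hyperbolic pencils on $X$ and on $Y$
which preserves the base curve and all the multiplicities $\mu_t$.
\item The variety $X$ is weakly special if and only if $Y$ is.
\end{enumerate}
\end{maintheorem}

Theorem~\ref{thm:A} follows from Theorem~\ref{thm:relations}.
Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Sections~\ref{sec:kernels}
and~\ref{sec:applications}, respectively.

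The proof starts from the support of the Fourier--Mukai kernel, as in
\cite{Kaw02}. Dividing by the equivalence relation generated by this support,
we fiber dense open subsets of $X$ and $Y$ over a common base, with
$K$-trivial fibers. This is a version, valid also in negative Kodaira
dimension, of Toda's comparison of Iitaka fibrations \cite{Tod06}; for the
Albanese morphism, compare \cite{LO22}. The main step is to show that the
boundaries of $X$ and $Y$ impose the same relations on the fundamental group of
the base. A small disk in $Y$ need not lift to the support of the kernel.
However, it has a collection of ramified covers which do lift and whose degrees
have greatest common divisor one. This comes from the divisibility theorem of
Esnault, Levine and Wittenberg \cite{ELW15}, applied to a complex of Euler
characteristic one. The behavior of the index under derived equivalence was
studied for K3 surfaces by Hassett and Tschinkel \cite{HT17}.

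\subsection*{Open questions}

Our results do not compare $T_X$ with $T_Y$, and the following questions are
not settled here.

\begin{enumerate}
\item \textbf{Finiteness.} Is finiteness of $\pi_1$ a derived invariant? If
$\pi_1(X)$ is finite, then outside the cases listed in Theorem~\ref{thm:B} we
only obtain that $\pi_1(Y)$ is virtually abelian. When $\omega_X$ is trivial,
our method gives nothing new.
\item \textbf{Commensurability.} Are $\pi_1(X)$ and $\pi_1(Y)$ always
commensurable up to finite kernels?
\end{enumerate}

\subsection*{Organization of the text}

Section~\ref{sec:prelim} recalls what we need about Fourier--Mukai kernels,
quotients by connected families, and $K$-trivial manifolds.
Section~\ref{sec:fibration} constructs the common base.
Section~\ref{sec:pi1} compares the fundamental groups, and
Section~\ref{sec:applications} contains the applications and an example.
Appendix~\ref{app:tools} proves a splitting lemma for the fundamental group of
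a fibered variety.

\subsection*{Conventions and Notations}

Varieties are defined over $\cc$ unless another field is named. Equivalences
are exact and linear over the ground field. Numerical equivalence is denoted by
$\equiv$. We omit base points, so a free loop determines an element of $\pi_1$
up to conjugacy.

\section{Preliminaries}\label{sec:prelim}

\subsection{Fourier--Mukai kernels}

Let $p$ and $q$ be the projections of $X\times Y$ to $X$ and $Y$. By Orlov's
theorem, the equivalence has the form
$$
\Phi(-)=Rq_*\bigl(P\otimes^L p^*(-)\bigr),\qquad P\in D^b(X\times Y).
$$
We use the following standard facts \cite[Chapters~5 and~6]{Huy06}. The object
$P$ also defines an equivalence $D^b(Y)\to D^b(X)$. The inverse of $\Phi$ has
kernel $P^\vee\otimes p^*\omega_X[n]$, and there is an isomorphism
$$
\theta:P\otimes p^*\omega_X\xrightarrow{\ \sim\ }P\otimes q^*\omega_Y,
$$
which we fix. Its iterates are denoted by
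$\theta^k:P\otimes p^*\omega_X^k\to P\otimes q^*\omega_Y^k$. The closed set
$$
Z:=\Supp P
$$
surjects onto $X$ and onto $Y$, with connected fibers in both cases. Supports
of perfect complexes are compatible with derived pullback.

\begin{lemma}\label{lem:curve}
Let $h:C\to Z$ be a morphism from a smooth connected projective curve. For some
$i$, the bundle $G:=\mathcal H^i(Lh^*P)/\mathrm{torsion}$ has positive rank,
and $\theta$ induces an isomorphism
$$
G\otimes(ph)^*\omega_X\simeq G\otimes(qh)^*\omega_Y .
$$
In particular, $\deg(ph)^*\omega_X=\deg(qh)^*\omega_Y$.
\end{lemma}

\begin{proof}
The support of $Lh^*P$ is all of $C$, so some cohomology sheaf has positive
rank. The construction of $G$ is functorial and commutes with tensoring by a
line bundle. The last assertion follows by taking determinants.
\end{proof}

\begin{lemma}\label{lem:sections}
Let $U\subset X$ be open and let $M$ be a line bundle on $U$. Then the natural
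map
$$
H^0(U,M)\longrightarrow\Hom_{U\times Y}(P,P\otimes p^*M)
$$
is an isomorphism. The same holds with $X$ and $Y$ interchanged.
\end{lemma}

\begin{proof}
The derived fiber of the perfect complex $Rp_*R\mathcal Hom(P,P)$ at $x$ is
$$
R\Hom(\Phi\oo_x,\Phi\oo_x)\simeq R\Hom(\oo_x,\oo_x).
$$
Hence all derived fibers of the cone of $\oo_X\to Rp_*R\mathcal Hom(P,P)$ lie in
degrees at least one, and so does the cone itself. Tensor with $M$ and take
cohomology over $U$.
\end{proof}

\subsection{Quotients by connected families}

Let $W$ be a normal projective variety, let $T$ be a projective variety, and
let $\mathcal U\subset W\times T$ be a closed subset which surjects onto $W$
and has connected fibers over $T$. Call two points of $W$ equivalent if they
are joined by a finite chain of these fibers. We use the quotient theorem of
Campana \cite{Cam81} in the form given in \cite[Theorem~IV.4.16]{Kol96}.

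\begin{theorem}\label{thm:quotient}
There are a dense open subset $W^\circ\subset W$ and a proper surjective
morphism $W^\circ\to B$ with connected fibers, each of which is a full
equivalence class in $W$.
\end{theorem}

\subsection{Manifolds with numerically trivial canonical class}\label{sec:BB}

Let $F$ be a connected projective manifold with $K_F\equiv0$. By the
Beauville--Bogomolov theorem \cite{Bea83}, the bundle $\omega_F$ is torsion,
and a finite \'etale cover of $F$ is the product of an abelian variety and a
simply connected manifold. Thus $\pi_1(F)$ is virtually abelian. Holomorphic
tensors on $F$ are parallel for a Ricci-flat K\"ahler metric. It follows that
$F$ is an abelian variety if $h^{1,0}(F)\geqslant\dim F$. It also follows that
$F$ does not rationally dominate a positive-dimensional variety of general
type, because the pullbacks of two pluricanonical forms of the same weight
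would have constant ratio.

\section{A common fibration}\label{sec:fibration}

\subsection{Construction of the base}

\begin{theorem}\label{thm:fibration}
There are dense open subsets $X^\circ\subset X$ and $Y^\circ\subset Y$, a
smooth connected affine variety $B$, and smooth projective surjective morphisms
$$
X^\circ\xrightarrow{\ f\ }B\xleftarrow{\ g\ }Y^\circ
$$
with the following properties.
\begin{enumerate}
\item The fibers of $f$ and $g$ are connected and have numerically trivial
canonical class.
\item One has
$Z\cap(X^\circ\times Y)=Z\cap(X\times Y^\circ)\subset X^\circ\times_BY^\circ$
as sets.
\end{enumerate}
\end{theorem}

For subsets $A\subset X$ and $A'\subset Y$, write
$$
Z(A):=q(Z\cap p^{-1}A),\qquad Z^t(A'):=p(Z\cap q^{-1}A').
$$
Both operations preserve closed sets. We call a closed subset of $X$ or $Y$
\emph{$K$-trivial} if the canonical class of the ambient variety has degree
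zero on every curve in it.

\begin{lemma}\label{lem:propagate}
The operations $Z$ and $Z^t$ preserve $K$-trivial closed subsets.
\end{lemma}

\begin{proof}
Let $A\subset X$ be $K$-trivial and let $D\subset Z(A)$ be an irreducible
curve. Since $Z\cap p^{-1}A$ is projective, it contains an irreducible curve
surjecting onto $D$. On its normalization, $p^*\omega_X$ has degree zero.
Lemma~\ref{lem:curve} then gives $K_Y\cdot D=0$. The argument for $Z^t$ is the
same.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibration}]
Consider the equivalence relation on $X\sqcup Y$ generated by $x\sim y$ for
$(x,y)\in Z$. Every class meets both $X$ and $Y$. The induced relation on $X$
is generated by the connected fibers of $Z\to Y$, and similarly for $Y$.
Theorem~\ref{thm:quotient} gives proper quotients
$$
f:X^\circ\to B_X,\qquad g:Y^\circ\to B_Y .
$$
After shrinking, both bases and both morphisms are smooth.

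The operations $Z$ and $Z^t$ are mutually inverse bijections between the
saturated subsets of $X$ and those of $Y$. On saturated subsets they commute
with complements, so they preserve open sets. Replace $X^\circ$ by the dense
open saturated subset $X^\circ\cap Z^t(Y^\circ)$, replace $Y^\circ$ by its image
under $Z$, and shrink the bases accordingly. Then
$$
Z^\circ:=Z\cap(X^\circ\times Y)=Z\cap(X\times Y^\circ)
$$
is proper over both bases. Its reduced image in $B_X\times B_Y$ maps properly
and bijectively to each factor. Since the bases are normal and the
characteristic is zero, this image is the graph of an isomorphism. Identify the
two bases by this isomorphism and pass to an affine open subset $B$. This
proves (2).

Let $X_b$ be a fiber of $f$ and let $x\in X_b$. Then $X_b$ is the union of the
closed sets $(Z^tZ)^k(\{x\})$ for $k\geqslant1$. Since $X_b$ is irreducible and
$\cc$ is uncountable, it equals one of them. By Lemma~\ref{lem:propagate}, it is
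$K$-trivial. Its normal bundle is trivial, so $K_{X_b}\equiv0$. The fibers of
$g$ are treated in the same way.
\end{proof}

Both properties are preserved when $B$ is shrunk, and we will do this without
further comment.

\subsection{Canonical covers of the fibers}\label{sec:covers}

By Section~\ref{sec:BB}, the canonical bundle of the generic fiber of $f$ is
torsion. Let $m$ be its order, and choose a nowhere vanishing section
$s_X\in H^0(X^\circ,\omega_X^m)$. By Theorem~\ref{thm:fibration}(2), morphisms
between twists of $P$ over $X^\circ\times Y$ are the same as those over
$X\times Y^\circ$. Lemma~\ref{lem:sections} therefore gives a unique section
$s_Y\in H^0(Y^\circ,\omega_Y^m)$ such that
\begin{equation}\label{eq:s}
\theta^m\circ(1_P\otimes p^*s_X)=1_P\otimes q^*s_Y
\qquad\text{on }X^\circ\times Y^\circ .
\end{equation}
The left-hand side is an isomorphism, so $s_Y$ vanishes nowhere. By symmetry,
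$m$ is also the order of the canonical bundle of the generic fiber of $g$.

Let $X^\natural$ be the complement of the zero section in the total space of
$\omega_{X^\circ}$, and put $S:=B\times\cc^*$. Define
$$
f^\natural:X^\natural\longrightarrow S,\qquad
(x,\eta)\longmapsto\bigl(f(x),\,\eta^m/s_X(x)\bigr).
$$
This morphism is smooth and projective. Its fibers are the cyclic \'etale covers
of degree $m$ which trivialize the canonical bundles of the fibers of $f$. The
geometric generic fiber is connected by the choice of $m$, so every fiber is
connected. We denote one of them by $F_X$. We define
$g^\natural:Y^\natural\to S$ and $F_Y$ in the same way, using $s_Y$.

\begin{lemma}\label{lem:orders}
Let $h:C\to Z$ be a morphism from a smooth connected projective curve whose
image meets $X^\circ\times Y^\circ$. Then, for every $c\in C$,
$$
\ord_c(ph)^*s_X=\ord_c(qh)^*s_Y ,
$$
where the two pullbacks are viewed as rational sections of $(ph)^*\omega_X^m$
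and $(qh)^*\omega_Y^m$.
\end{lemma}

\begin{proof}
Let $G$ be the bundle of Lemma~\ref{lem:curve}. Near $c$, trivialize $G$ and
the pullbacks of the two canonical bundles. Then $\theta$ becomes a matrix
$\Theta$ which is regular and invertible at $c$, and the two sections become
rational functions $a_X$ and $a_Y$. Equation~\eqref{eq:s} says that
$a_X\Theta^m=a_Y\cdot\mathrm{id}$. Hence $a_Y/a_X$ is a unit at $c$.
\end{proof}

\section{Comparison of fundamental groups}\label{sec:pi1}

\subsection{The common quotient}

The fibration $f^\natural$ gives an exact sequence
$$
\pi_1(F_X)\longrightarrow\pi_1(X^\natural)\longrightarrow
\pi_1(S)=\pi_1(B)\times\zz\longrightarrow1 .
$$
The natural map $\pi_1(X^\natural)\to\pi_1(X)$ is surjective. Therefore
$$
N_X:=\operatorname{Im}\bigl(\pi_1(F_X)\to\pi_1(X)\bigr)
$$
is a normal subgroup, and
\begin{equation}\label{eq:quotient}
\pi_1(X)/N_X\simeq\pi_1(S)/R_X,\qquad
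R_X:=f^\natural_*\ker\bigl(\pi_1(X^\natural)\to\pi_1(X)\bigr).
\end{equation}
We define $N_Y$ and $R_Y$ in the same way.

\begin{theorem}\label{thm:relations}
The normal subgroups $R_X$ and $R_Y$ of $\pi_1(S)$ are equal.
\end{theorem}

We first describe generators of these subgroups and then show how to transport
them from one side to the other.

\begin{definition}
A \emph{branch} of $X$ is a morphism $\delta:C\to X$ from a smooth connected
projective curve whose image meets $X^\circ$, together with a point $c\in C$.
If $\gamma$ is a small positive loop around $c$, we put
$$
[\delta,c]:=\bigl((f\delta)_*\gamma,\,-\ord_c\delta^*s_X\bigr)
\in\pi_1(B)\times\zz .
$$
This element is defined up to conjugacy. Branches of $Y$ and their classes are
defined using $g$ and $s_Y$.
\end{definition}

\begin{lemma}\label{lem:generators}
The group $R_X$ is normally generated by the element $(1,m)$ and the classes of
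all branches of $X$.
\end{lemma}

\begin{proof}
The kernel of $\pi_1(X^\natural)\to\pi_1(X^\circ)$ is generated by the circle in
a fiber of $X^\natural\to X^\circ$, and its image in $\pi_1(S)$ is $(1,m)$.

Let $(\delta,c)$ be a branch. A local generator of $\delta^*\omega_X$ at $c$
lifts $\delta(\gamma)$ to a loop in $X^\natural$ whose image in $\pi_1(S)$ is
$[\delta,c]$. Since $\delta(\gamma)$ bounds a disk in $X$, this class lies in
$R_X$. Conversely, since $X$ is smooth, the kernel of
$\pi_1(X^\circ)\to\pi_1(X)$ is normally generated by meridians of the divisorial
components of $X\setminus X^\circ$. Each meridian is of the form
$\delta(\gamma)$ for a curve transverse to the component at a general point.
\end{proof}

The next lemma is the main point. The divisibility statement in its proof is
the characteristic-zero case of the main theorem of \cite{ELW15}. We include the
argument, since we need it in terms of branches.

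\begin{lemma}\label{lem:coprime}
Let $(\delta:C\to Y,\,c)$ be a branch. There are finitely many finite morphisms
$u_j:C_j\to C$ of smooth connected projective curves, points
$c_j\in u_j^{-1}(c)$, and morphisms $h_j:C_j\to Z$ with $qh_j=\delta u_j$, such
that the ramification indices $e_j$ of $u_j$ at $c_j$ have greatest common
divisor one.
\end{lemma}

\begin{proof}
Put $Z_C:=Z\times_YC\subset X\times C$. It is projective and surjects onto $C$,
so triples $(u,c',h)$ as in the statement exist. Let $d$ be the greatest common
divisor of the ramification indices of all such triples. We have to show that
$d=1$. Let $K=\cc(C)$, and let $Z_K\subset X_K$ be the generic fiber of
$Z_C\to C$.

We claim that $d$ divides $\chi(X_K,E)$ for every $E\in D^b(X_K)$ whose
cohomology is supported on $Z_K$. By d\'evissage and induction on the dimension
of the support, the Grothendieck group of such complexes is generated by the
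classes $R\nu_*\oo_{W_K}$, where $\nu:W\to Z_C$ is a projective resolution of an
irreducible closed subset dominating $C$. It therefore suffices to show that
$d$ divides $\chi(\oo_{W_K})$.

Write the fiber of $W\to C$ over $c$ as $W_c=\sum a_iD_i$. A curve in $W$
meeting $D_i$ transversely at a general point gives a triple with ramification
index $a_i$. Thus $d$ divides every $a_i$, and $W_c=dD$ for an effective divisor
$D$. Since $W_c^2=0$ in cohomology, we have $D^2=0$ in $H^4(W,\qq)$. By flatness
and Hirzebruch--Riemann--Roch,
$$
\chi(\oo_{W_K})=\chi(\oo_{dD})=\int_W(1-e^{-dD})\td(W)
=d\int_WD\cdot\td(W)=d\,\chi(\oo_D).
$$
This proves the claim.

Now choose $A\in D^b(X)$ with $\Phi(A)\simeq\oo_Y$. Let $E$ be the derived
pullback of $P\otimes^Lp^*A$ along $X_K\to X\times Y$. It is supported on $Z_K$.
By base change, $R\Gamma(X_K,E)$ is the pullback of $\Phi(A)$ to
$\operatorname{Spec}K$. Hence $\chi(X_K,E)=1$, and so $d=1$.
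\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relations}]
Let $(\delta,c)$ be a branch of $Y$, and let $\rho\in\pi_1(S)$ represent its
class. Take $(u_j,c_j,h_j)$ as in Lemma~\ref{lem:coprime}, and put
$\delta_j:=ph_j$. By Theorem~\ref{thm:fibration}(2), the pair $(\delta_j,c_j)$
is a branch of $X$, and $f\delta_j=g\delta u_j$ on a punctured neighborhood of
$c_j$. By Lemma~\ref{lem:orders},
$$
\ord_{c_j}\delta_j^*s_X=e_j\ord_c\delta^*s_Y .
$$
Consequently, $[\delta_j,c_j]$ is conjugate to $\rho^{e_j}$. Since $R_X$ is
normal, it contains $\rho^{e_j}$ for every $j$. The $e_j$ have greatest common
divisor one, so $\rho\in R_X$. Lemma~\ref{lem:generators}, applied to $Y$, now
gives $R_Y\subset R_X$. The opposite inclusion follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $R:=R_X=R_Y$ and $\Gamma:=\pi_1(S)/R$, and use \eqref{eq:quotient}. The
manifolds $F_X$ and $F_Y$ have trivial canonical bundle, so their fundamental
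groups are finitely generated and virtually abelian.
\end{proof}

\subsection{The abelian parts of the kernels}\label{sec:kernels}

So far we have only used the support of $P$ over $B$. To prove
Theorem~\ref{thm:B}, we need an equivalence between the fibers.

\begin{proposition}\label{prop:H1}
The representations $H_1(F_X,\qq)$ and $H_1(F_Y,\qq)$ of $\pi_1(S)$ are
isomorphic.
\end{proposition}

The first half of the following lemma is of the same kind as the results of
\cite{Tod06,LO22}. The second half is the lifting to canonical covers of
Bridgeland and Maciocia \cite{BM17}, carried out over a function field.

\begin{lemma}\label{lem:generic}
The generic fibers of $f^\natural$ and $g^\natural$ are derived equivalent over
$\cc(S)$.
\end{lemma}

\begin{proof}
The kernels of $\Phi$ and of its inverse are both supported on $Z$. By
Theorem~\ref{thm:fibration}(2), their restrictions define mutually inverse
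equivalences between the dg categories of quasi-coherent complexes on $X^\circ$
and $Y^\circ$. The Hochschild cohomology of either category vanishes in negative
degrees and equals $\oo(B)$ in degree zero. Let $\varphi$ be the induced
automorphism of $\oo(B)$. For $a\in\oo(B)$, the function
$p^*f^*a-q^*g^*\varphi(a)$ acts as zero on $P|_{X^\circ\times Y^\circ}$, so it
vanishes on the support. Hence $\varphi$ is the identity.

An $\oo(B)$-linear structure on such a category is an $E_2$-algebra map from
$\oo(B)$ to its Hochschild cochain complex. Since $\oo(B)$ is discrete and the
target has no negative cohomology, such a map is determined, up to contractible
choice, by the ring homomorphism in degree zero. The equivalence is therefore
$\oo(B)$-linear. By \cite[Theorem~1.2]{BFN10}, it is given by a kernel $Q$ on
$X^\circ\times_BY^\circ$ whose pushforward is $P|_{X^\circ\times Y^\circ}$. In
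particular, $Q$ defines an equivalence between the generic fibers $X_\eta$ and
$Y_\eta$ over $\cc(B)$.

Trivialize $\omega_B$ at the generic point. Over $\cc(B)$ there is an
isomorphism $\theta_Q:Q\otimes p^*\omega_{X_\eta}\to Q\otimes q^*\omega_{Y_\eta}$.
By Lemma~\ref{lem:sections}, its pushforward differs from $\theta$ by an element
of $\cc(B)^*$. Rescale $\theta_Q$ so that the two agree. The endomorphisms of
$Q$ over $\cc(B)$ are scalars, so \eqref{eq:s} also holds for $Q$ and
$\theta_Q$.

Extend scalars to $L=\cc(S)=\cc(B)(u)$. Tensor product with the canonical
bundle, together with the trivialization $us_X$ of its $m$-th power, defines an
action of $\zz/m\zz$ on $\Perf(X_{\eta,L})$. Its equivariant objects are the
perfect modules over the algebra $\bigoplus_{i=0}^{m-1}\omega^{-i}$ determined
by $us_X$. They thus form the category of perfect complexes on the generic
fiber of $f^\natural$. The same holds for $Y$, with $us_Y$. By \eqref{eq:s},
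the pair $(Q,\theta_Q)$ intertwines the two actions. No higher compatibilities
arise, again because negative Hochschild cohomology vanishes. Passing to
equivariant objects proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:H1}]
Derived equivalent smooth projective varieties over a field of characteristic
zero have Picard varieties which are isogenous over that field. This is proved
over $\cc$ in \cite{PS11}, and over arbitrary fields in \cite{Hon18} and its
appendix. By Lemma~\ref{lem:generic}, the relative Picard varieties of
$f^\natural$ and $g^\natural$ are therefore isogenous over a dense open subset
$S'\subset S$. This identifies $R^1f^\natural_*\qq$ with $R^1g^\natural_*\qq$ on
$S'$. Since $\pi_1(S')\to\pi_1(S)$ is surjective, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorem~\ref{thm:relations} and Proposition~\ref{prop:H1}, we may identify
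the $\Gamma$-modules of coinvariants
$$
V:=H_1(F_X,\qq)_R\simeq H_1(F_Y,\qq)_R .
$$
The variety $X^\natural$ is open in $\mathbb P(\omega_X\oplus\oo_X)$, whose
fundamental group is $\pi_1(X)$. Lemma~\ref{lem:cocycle} shows that
$H_1(N_X,\qq)=V$, and gives a crossed homomorphism $c_X:\pi_1(X)\to V$
extending the natural map $N_X\to V$. Together with the projection to $\Gamma$,
it defines a homomorphism
$$
\pi_1(X)\longrightarrow V\rtimes\Gamma
$$
with kernel $T_X$. The image $\Lambda_X$ of $N_X$ is a $\Gamma$-stable lattice
in $V$. Define $c_Y$ and $\Lambda_Y$ likewise.

Choose $k\geqslant1$ such that $\Lambda:=k^{-1}(\Lambda_X+\Lambda_Y)$ contains
the values of $c_X$ and $c_Y$ on finite generating sets. By the cocycle
identity, it contains all their values. The image of $\pi_1(X)$ in
$\Lambda\rtimes\Gamma$ surjects onto $\Gamma$ and contains $\Lambda_X$, so it has
finite index. The same holds for $Y$.

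It remains to treat the three special cases. In case (1), the ratio of two
sections of the same power of $\omega_X$ is constant on a general fiber of $f$,
so $\dim B\geqslant n-2$. In case (2), the base $B$ is not a point, since
otherwise $X$ itself would be a fiber. In both cases $F_X$ and $F_Y$ have
dimension at most two and trivial canonical bundle. Each is thus a point, an
abelian variety or a K3 surface.

In case (3), a general fiber $X_b$ of $f$ has maximal Albanese dimension, so it
is an abelian variety by Section~\ref{sec:BB}. Hence $F_X$ is abelian.
Proposition~\ref{prop:H1} gives $h^{1,0}(F_Y)=\dim F_Y$, so $F_Y$ is abelian as
well.

In all three cases $N_X$ and $N_Y$ are finitely generated abelian groups, and
$T_X$ and $T_Y$ are their torsion subgroups.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Group-theoretic invariants}

\begin{proof}[Proof of Theorem~\ref{thm:C}(1)--(3)]
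The groups $N_X$ and $N_Y$ are amenable. Hence amenability and the quotient by
the amenable radical are the same for $\pi_1(X)$, $\Gamma$ and $\pi_1(Y)$. By
Gromov's mapping theorem \cite[Section~3.1]{Gro82}, both $H_b^*(X,\mathbb R)$
and $H_b^*(Y,\mathbb R)$ are isometrically isomorphic to
$H^*_b(\Gamma,\mathbb R)$. This proves (2).

A free group of rank two has no nontrivial virtually abelian normal subgroup.
Thus $\pi_1(X)$ is large if and only if $\Gamma$ is, and likewise for $Y$. A
Zariski-dense subgroup of $G$ has no such subgroup either, because the closure
of one would be a normal subgroup of $G$ with commutative identity component.
Hence all Zariski-dense representations of $\pi_1(X)$ or $\pi_1(Y)$ in $G$
factor through $\Gamma$. This proves (3).

Suppose that $\pi_1(X)$ is virtually nilpotent. Then so is $\Gamma$, and
$\pi_1(Y)$ is virtually polycyclic. A virtually polycyclic K\"ahler group is
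virtually nilpotent by \cite{AN99}.

Finally, suppose that $\pi_1(X)$, and hence $\Gamma$, is virtually abelian. Let
$A\subset N_Y$ be a characteristic free abelian subgroup of finite index. The
virtually polycyclic group $\pi_1(Y)/A$ is residually finite. We can therefore
choose a subgroup $\pi'\subset\pi_1(Y)$ of finite index such that
$N':=\pi'\cap N_Y$ is contained in $A$. Take the corresponding \'etale cover of
$\mathbb P(\omega_Y\oplus\oo_Y)$, and let $U'\to S'$ be the Stein factorization
of the induced family over $S$. The image in $\pi'$ of the fundamental group of
its fiber is $N'$. Since $N'$ is free abelian, Lemma~\ref{lem:cocycle} embeds
$\pi'$ in $V'\rtimes\Gamma'$, where $V'=N'\otimes\qq$ and
$\Gamma'=\pi'/N'\subset\Gamma$.

The module $V'$ is a quotient of the first homology of the fiber of $U'\to S'$.
By \cite[Corollaire~4.2.9]{Del71}, the Zariski closure of the image of $\Gamma'$
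in $\mathrm{GL}(V')$ has semisimple identity component. As $\Gamma'$ is
virtually abelian, this image is finite. Therefore $V'\rtimes\Gamma'$ is
virtually abelian, and so is $\pi_1(Y)$.
\end{proof}

\subsection{Pencils and weak specialness}

\begin{proof}[Proof of Theorem~\ref{thm:C}(4)]
Let $\phi:X\to\Sigma$ be a hyperbolic pencil with multiplicities $\mu_t$. The
hyperbolic orbifold $(\Sigma,\mu)$ has a finite orbifold-\'etale cover by a curve
of genus at least two, and the normalized pullback of this cover to $X$ is
\'etale. By Section~\ref{sec:BB}, the morphism $\phi$ contracts every fiber of
$f$. Thus $\phi=\psi f$ on $X^\circ$ for a morphism $\psi:B\to\Sigma$. Put
$$
\phi':=\psi g:Y\dashrightarrow\Sigma .
$$
The field $\cc(\Sigma)$ is algebraically closed in $\cc(B)$, and hence in
$\cc(Y)$.

Let $(\delta,c)$ be a branch of $Y$ such that $\phi'\delta$ is nonconstant.
Suppose that the extension of $\phi'\delta$ to $C$ sends $c$ to $t$ with
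ramification index $k$. With the notation of Lemma~\ref{lem:coprime}, the
morphism $\phi ph_j$ has ramification index $ke_j$ at $c_j$. Since the divisor
$\phi^*t$ is divisible by $\mu_t$, we get $\mu_t\mid ke_j$ for every $j$, and so
$\mu_t\mid k$.

Resolve $\phi'$ by blow-ups with smooth centers. Applying the preceding
paragraph to curves transverse to the components of a fiber, we see that the
fiber over $t$ of the resolved map is divisible by $\mu_t$. The
Riemann--Hurwitz formula then shows that the resolved map is constant on every
rational curve. The fibers of the resolution are rationally chain connected, so
$\phi'$ is already a morphism. It has connected fibers, and its multiplicities
are divisible by the $\mu_t$. In particular, it is a hyperbolic pencil. The same
construction applied to $\phi'$ returns $\phi$, so the multiplicities are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(5)]
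Suppose that a connected finite \'etale cover $X'\to X$ has a dominant rational
map to a positive-dimensional variety $M$ of general type. Let
$X'^\circ\to B'\to B$ be the Stein factorization over $B$. Every subvariety
through a very general point of $M$ is of general type. By
Section~\ref{sec:BB}, the map to $M$ therefore contracts the general fiber of
$X'^\circ\to B'$, and factors through $B'$.

The set $\pi_0$ of a fiber of $X'^\circ\to B$ is a quotient of the fiber of
$X'\to X$, and $N_X$ acts trivially on it. Hence the monodromy of $B'\to B$,
viewed as an action of $\pi_1(S)$, is trivial on $R_X=R_Y$. It follows that the
connected cover $Y^\circ\times_BB'$ extends to a finite \'etale cover of $Y$.
This cover dominates $B'$, and therefore $M$. The converse follows by symmetry.
\end{proof}

\subsection{The kernels cannot be taken finite}

The example of \cite{Bak09,Sch12} shows that $N_X$ and $N_Y$ cannot be omitted.
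The following example shows that finite kernels do not suffice. It uses dual
isotrivial abelian fibrations, as does the construction of Addington and Bragg
\cite{AB23}.

\begin{example}\label{ex:sharp}
Let $\widetilde C\to C$ be a connected \'etale $\mathfrak S_3$-cover of a curve
of genus $g\geqslant2$, and let $E$ be an elliptic curve. Let $L$ be the root
lattice $A_2$ with its Weyl group action, and let $L^*$ be the weight lattice.
Then
$$
X=\bigl(\widetilde C\times(E\otimes L)\bigr)/\mathfrak S_3,\qquad
Y=\bigl(\widetilde C\times(E\otimes L^*)\bigr)/\mathfrak S_3
$$
are dual abelian schemes over $C$, so the relative Poincar\'e bundle gives
$D^b(X)\simeq D^b(Y)$. Their fundamental groups are
$L^{\oplus2}\rtimes\pi_1(C)$ and $(L^*)^{\oplus2}\rtimes\pi_1(C)$. The
coinvariants of $\mathfrak S_3$ on $L$ vanish, while those on $L^*$ are
$L^*/L\simeq\zz/3\zz$. Hence
$$
H_1(X,\zz)\simeq\zz^{2g},\qquad H_1(Y,\zz)\simeq\zz^{2g}\oplus(\zz/3\zz)^2 .
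$$
The two fundamental groups are torsion-free and not isomorphic, so they have no
isomorphic quotients by finite normal subgroups.
\end{example}

\appendix
\section{Cohomological tools}\label{app:tools}

\begin{lemma}\label{lem:cocycle}
Let $W$ be a smooth connected projective variety and let $U\subset W$ be a dense
open subset. Let $h:U\to S$ be a smooth projective surjective morphism with
connected fiber $F$ onto a smooth quasi-projective variety. Let $N$ be the image
of $\pi_1(F)$ in $\pi_1(W)$, and put
$$
\Gamma:=\pi_1(W)/N,\qquad R:=\ker\bigl(\pi_1(S)\to\Gamma\bigr),\qquad
V:=H_1(F,\qq)_R .
$$
Then $H_1(N,\qq)\simeq V$ as $\Gamma$-modules, and the natural map $N\to V$
extends to a crossed homomorphism $\pi_1(W)\to V$.
\end{lemma}

\begin{proof}
After blowing up $W$ outside $U$, which does not change $\pi_1(W)$, we may
assume that $h$ extends to a morphism $\bar h:W\to\overline S$ to a smooth
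projective compactification of $S$. Since $h$ is proper, we have
$\bar h^{-1}(S)=U$.

The $\Gamma$-module $V$ defines a local system $\mathbb V$ on $W$ whose
restriction to $U$ is pulled back from $S$. It is semisimple, because
$H_1(F,\qq)$ is a semisimple $\pi_1(S)$-module by
\cite[Th\'eor\`eme~4.2.6]{Del71}. By the decomposition theorem for semisimple
local systems on smooth projective varieties \cite{Sab05}, the complex
$R\bar h_*\mathbb V_\cc$ is a direct sum of shifted intersection complexes. One
of its summands is the shifted intersection complex of the local system
$R^1h_*\mathbb V_\cc$. It contributes the direct summand
$$
IH^0(\overline S,R^1h_*\mathbb V_\cc)=H^0(S,R^1h_*\mathbb V_\cc)
$$
to $H^1(W,\mathbb V_\cc)$. Therefore the restriction map
$$
H^1(\pi_1(W),V)=H^1(W,\mathbb V)\longrightarrow
H^0(S,R^1h_*\mathbb V)=\Hom_{\pi_1(S)}\bigl(H_1(F,\qq),V\bigr)
$$
is surjective after tensoring with $\cc$, and hence is surjective.

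Choose a cocycle $c$ whose class maps to the canonical projection. Since
$\pi_1(F)$ acts trivially on $V$, the pullback of $c$ to $\pi_1(F)$ is exactly
the natural map $\pi_1(F)\to V$. On the other hand, the surjection
$H_1(F,\qq)\to H_1(N,\qq)$ is $\pi_1(S)$-equivariant, and $R$ acts trivially on
its target. It thus induces a surjection $V\to H_1(N,\qq)$. The map induced by
$c|_N$ is a left inverse of this surjection, so both are isomorphisms.
\end{proof}

\end{document}
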